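\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\CH}{\mathsf{CH}}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\sd}{\mathbin{\triangle}}

\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cf}{cf}

\title{$\aleph_2$-Souslin Trees from $\CH$ and $\square_{\omega_1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that $\CH$ and $\square_{\omega_1}$ together yield an $\aleph_2$-Souslin tree, with no diamond and no hypothesis on $2^{\aleph_1}$. Hence if $\CH$ holds and there is no such tree, then $\aleph_2$ is Mahlo in $L$. The previous lower bound, due to Shelah and Stanley \cite{s_forcing}, was an inaccessible. A theorem of Susice \cite{susice} shows that $\square_{\omega_1,2}$ would not suffice. If moreover $\mathfrak{b}_{\omega_1}=\aleph_2$, then $\square(\omega_2)$ is enough, and the lower bound rises to a weakly compact cardinal.
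\end{abstract}

\section{Introduction}

For a regular uncountable cardinal $\kappa$, a \emph{$\kappa$-Souslin tree} is a tree of height $\kappa$ in which every chain and every antichain has size less than $\kappa$. The \emph{Souslin Hypothesis} $\SH(\kappa)$ asserts that there is no such tree.

Laver and Shelah \cite{laver_shelah} forced $\CH+\SH(\aleph_2)$ from a weakly compact cardinal. In the other direction, Shelah and Stanley \cite{s_forcing} proved in 1982 that $\CH+\SH(\aleph_2)$ makes $\aleph_2$ inaccessible in $L$, by building a Souslin tree from $\CH$ and a morass. To our knowledge this lower bound has not been improved since.

The natural way to improve it is to replace the morass by Jensen's principle $\square_{\omega_1}$, which holds unless $\aleph_2$ is Mahlo in $L$ \cite{jensen}. Write $\Lim(C)$ for the set of nonzero limit points of $C$ below $\sup C$. A \emph{$\square_\mu$-sequence} is a sequence $\langle C_\beta \colon \beta\in\Lim(\mu^+)\rangle$ such that:
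\begin{enumerate}[(1)]
\item $C_\beta$ is club in $\beta$.
\item $C_\eta=C_\beta\cap\eta$ whenever $\eta\in\Lim(C_\beta)$.
\item $\otp C_\beta\le\mu$.
\end{enumerate}
The weaker principle $\square(\mu^+)$ replaces (3) by the demand that there be no \emph{thread}, that is, no club $D\subseteq\mu^+$ with $D\cap\eta=C_\eta$ for all $\eta\in\Lim(D)$. The weaker principle $\square_{\mu,2}$ allows two clubs at each $\beta$.

Does $\CH+\square_{\omega_1}$ imply that there is an $\aleph_2$-Souslin tree? Positive answers are known under several additional hypotheses. By a theorem of Gregory \cite{gregory} it suffices to add $2^{\aleph_1}=\aleph_2$, and in that case Rinot \cite{rinot_gch} showed that $\square(\omega_2)$ may be used in place of $\square_{\omega_1}$. When $2^{\aleph_1}>\aleph_2$, Shelah and Stanley \cite{gma} obtained a tree by adding Baumgartner's generalization of Martin's Axiom. The closest result to ours is that of Lambie-Hanson and Rinot \cite{sdfa}, who built a $\theta^{++}$-Souslin tree from $\diamondsuit(\theta^+)$ and a weak form of $\square_{\theta^+}$. For uncountable $\theta$ the diamond follows from $2^\theta=\theta^+$ by Shelah's theorem \cite{diamonds}, and they deduced that $2^\theta=\theta^+$ and $\SH(\theta^{++})$ together make $\theta^{++}$ Mahlo in $L$. Since $\CH$ does not imply $\diamondsuit$, the original case $\theta=\omega$ was left open.

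We answer the question positively. For every infinite $\theta$, if $2^\theta=\theta^+$ and $\square_{\theta^+}$ hold then there is a $\theta^{++}$-Souslin tree, which may be taken to be either uniformly coherent or $\theta^+$-complete (Theorem \ref{main}). Thus $\CH+\SH(\aleph_2)$ requires a Mahlo cardinal.

Our argument has a counterpart in Susice's proof \cite{susice} that the Laver--Shelah theorem is compatible with $\square_{\omega_1,2}$. There a left and a right condition are extended infinitely often, so as to separate infinitely many pairs of nodes. Each condition carries a thread through an initial part of the square sequence. The two threads acquire a common limit point, and width two is what allows both to be recorded there. Our situation is the opposite one. In a sequence of width one, two clubs which have parted have no further common limit point, so they alternate only finitely often. We arrange that the comparison of a left and a right node is therefore decided by finitely many choices, and that suitable choices make the nodes comparable. Countably many trees are enough to try every finite set of choices, and one of these trees must be Souslin.

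Several ideas are borrowed. Coloring sequences of nodes so that two sequences of the same color are comparable in some coordinate is the mechanism of the super-Souslin trees of \cite{s_forcing}. The function $\rho$ of Section \ref{matrix} is a variant of Todorcevic's \cite{partitioning,walks}, and combining such a function with a generic parameter goes back to his construction of a Souslin tree from a Cohen real. Branches are defined along the clubs $C_\beta$ as in Brodsky and Rinot \cite{microscopic}. Rinot \cite{rinot_regular} also uses a small dense subset of a product to index candidates of which one succeeds.

Finally, we apply the main theorem to weaken the hypothesis $2^{\aleph_1}=\aleph_2$ in the result of \cite{rinot_gch} to $\mathfrak{b}_{\omega_1}=\aleph_2$ (Theorem \ref{second}). A small bounding number was used earlier in this context by Rinot \cite{rinot_ideal}, but together with $2^{\aleph_1}=\aleph_2$. We do not decide whether $\CH+\SH(\aleph_2)$ alone requires a weakly compact cardinal.

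\section{The Matrix of a Square Sequence}\label{matrix}

Until the end of Section \ref{obtaining}, $\theta$ is an infinite cardinal, $\mu=\theta^+$, $\kappa=\mu^+$, and $\langle C_\beta\colon\beta\in\Lim(\kappa)\rangle$ is a $\square_\mu$-sequence. We may assume that $0\in C_\beta$ for all $\beta$. A \emph{block of $\beta$} is an interval $[\gamma,\delta)$, where $\gamma<\delta$ are consecutive elements of $C_\beta$. The blocks of $\beta$ partition $\beta$.

A \emph{stage} is an ordinal below the ordinal product $\mu\cdot\mu$. Each stage is uniquely of the form $\mu\cdot\nu+\tau$ with $\nu,\tau<\mu$, and any set of at most $\theta$ stages is bounded by a stage.

\begin{defn}
By recursion on $\beta<\kappa$ we define a set $F_\sigma(\beta)$ for each stage $\sigma$. Let $F_\sigma(0)=\{0\}$ and $F_\sigma(\beta+1)=F_\sigma(\beta)\cup\{\beta+1\}$.

For limit $\beta$ we first define a function $\ell_\beta$ from $C_\beta$ to the stages. Let $\ell_\beta(0)=0$, and take suprema at limit points of $C_\beta$. Given a block $[\gamma,\delta)$ of $\beta$, let $\nu<\mu$ be least such that $\ell_\beta(\gamma)\le\mu\cdot\nu$ and $\gamma\in F_{\mu\cdot\nu}(\delta)$, and put
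\[
\ell_\beta(\delta)=\mu\cdot\nu+\otp F_{\mu\cdot(\nu+1)}(\delta).
\]
We call $\ell_\beta(\delta)$ the \emph{label} of the block. Then let
\[
F_\sigma(\beta)=\{\beta\}\cup\bigcup\{F_\sigma(\gamma)\colon\gamma\in C_\beta,\ \ell_\beta(\gamma)\le\sigma\}.
\]
\end{defn}

\begin{lem}\label{F}
The recursion is well defined, and for all $\beta<\kappa$:
\begin{enumerate}[(a)]
\item $F_\sigma(\beta)$ is a closed subset of $\beta+1$ of size at most $\theta$ which contains $0$ and $\beta$.
\item The sets $F_\sigma(\beta)$ increase with $\sigma$, and their union is $\beta+1$.
\item If $\xi\in F_\sigma(\beta)$ then $F_\sigma(\xi)=F_\sigma(\beta)\cap(\xi+1)$.
\item If $\beta$ is a limit then $\ell_\beta$ is strictly increasing, and $\ell_\eta=\ell_\beta\restriction C_\eta$ for all $\eta\in\Lim(C_\beta)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $\beta$, and only the limit case needs an argument. By (a) and (b) below $\beta$, and since proper initial segments of $C_\beta$ have size at most $\theta$, the function $\ell_\beta$ is defined and its values are stages. The order type occurring in a label is nonzero. So $\ell_\beta$ is strictly increasing, and different blocks of $\beta$ use different ordinals $\nu$. The rest of (d) holds because $\ell_\beta(\gamma)$ depends only on $C_\beta\cap(\gamma+1)$.

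Fix $\sigma$ and let $D=\{\gamma\in C_\beta\colon\ell_\beta(\gamma)\le\sigma\}$. This is an initial segment of $C_\beta$ which contains $0$ and is closed in $\beta$. At most $\theta$ blocks of $\beta$ have label at most $\sigma$, so $|D|\le\theta$.

We check by induction on $\delta\in D$ that $D\cap\delta\subseteq F_\sigma(\delta)$. For $\delta\in\Lim(C_\beta)$ this follows from (d) and the definition of $F_\sigma(\delta)$. If $[\gamma,\delta)$ is a block, then $\gamma\in F_\sigma(\delta)$ by the choice of its label, and so $D\cap\delta\subseteq F_\sigma(\gamma)\subseteq F_\sigma(\delta)$.

By (c) below $\beta$, the sets $F_\sigma(\gamma)$ for $\gamma\in D$ therefore end-extend one another. Either $D=C_\beta$, or $D$ has a largest element $\gamma$ and $F_\sigma(\beta)=F_\sigma(\gamma)\cup\{\beta\}$. In both cases (a) and (c) follow. Part (b) is immediate from (b) below $\beta$.
\end{proof}

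Call $\delta$ a \emph{$\sigma$-top} if some limit ordinal has a block $[\gamma,\delta)$ with label $\sigma$. The order type was included in the label for the sake of the next lemma.

\begin{lem}\label{top}
Let $\sigma=\mu\cdot\nu+\tau$, where $\nu,\tau<\mu$. If $\delta$ is a $\sigma$-top then $\otp F_\sigma(\delta)\le\tau$. Each set $F_\sigma(\beta)$ contains at most one $\sigma$-top.
\end{lem}

\begin{proof}
Let $\sigma^*=\mu\cdot(\nu+1)$. Every $\sigma$-top $\delta$ satisfies $\otp F_{\sigma^*}(\delta)=\tau$, which gives the first statement. If $\delta<\delta'$ both lie in $F_\sigma(\beta)\subseteq F_{\sigma^*}(\beta)$, then $F_{\sigma^*}(\delta)$ is a proper initial segment of $F_{\sigma^*}(\delta')$. So these two sets cannot both have order type $\tau$.
\end{proof}

\begin{defn}
Let $E_\sigma(\beta)=\{\zeta\colon\zeta+1\in F_\sigma(\beta)\}$. For $\zeta<\beta$ let $\rho(\zeta,\beta)$ be the least stage $\sigma$ such that $\zeta\in E_\sigma(\beta)$.
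\end{defn}

By Lemma \ref{F}(c) we have $E_\sigma(\xi)=E_\sigma(\beta)\cap\xi$ whenever $\xi\in F_\sigma(\beta)$. It follows that $E_\sigma(\alpha)\cap E_\sigma(\beta)$ is always an initial segment of both $E_\sigma(\alpha)$ and $E_\sigma(\beta)$.

Clearly $\rho(\beta,\beta+1)=0$, and $\rho(\zeta,\beta+1)=\rho(\zeta,\beta)$ for $\zeta<\beta$. If $\zeta$ lies in the block $[\gamma,\delta)$ of $\beta$, then $\zeta+1\in F_\sigma(\beta)$ exactly when $\ell_\beta(\delta)\le\sigma$ and $\zeta+1\in F_\sigma(\delta)$. In other words,
\begin{equation}\label{rho}
\rho(\zeta,\beta)=\max\{\ell_\beta(\delta),\rho(\zeta,\delta)\}.
\end{equation}

\section{Amalgamating Left and Right Nodes}

In this section and the next we assume $2^\theta=\mu$, so that $\mu^\theta=\mu$. We also fix an infinite cardinal $\chi\le\mu$.

For $s,t\subseteq\theta\times\kappa$, write $s+t$ for the symmetric difference, $(s)_n$ for the section $\{\zeta\colon(n,\zeta)\in s\}$, and $s\restriction X$ for $s\cap(\theta\times X)$. We say that $s$ and $t$ \emph{agree on $X$} if $s\restriction X=t\restriction X$, and \emph{agree at $\zeta$} if they agree on $\{\zeta\}$. The \emph{support} of $s$ is $\bigcup_{n<\theta}(s)_n$.

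A \emph{pattern} is a set $s\subseteq\theta\times\kappa$ all of whose sections have size less than $\chi$. The patterns form a group under $+$, and their supports have size at most $\theta$. The \emph{height} of a pattern is the least ordinal which includes its support. There are at most $\mu$ patterns of each height, so we may fix a function $\iota$ from the patterns to $\mu$ which is injective on the patterns of each height.

\begin{defn}
A pattern $s$ is \emph{$\sigma$-small} if $\mu\cdot\iota(s\restriction\xi)\le\sigma$ for all $\xi<\kappa$. Let $P_\sigma(\beta)$ be the group generated by the $\sigma$-small patterns whose support is included in $E_\sigma(\beta)$.
\end{defn}

\begin{lem}\label{P}
For all $\beta<\kappa$:
\begin{enumerate}[(a)]
\item $|P_\sigma(\beta)|\le\theta$, and all members of $P_\sigma(\beta)$ have support included in $E_\sigma(\beta)$.
\item The groups $P_\sigma(\beta)$ increase with $\sigma$, and every pattern of height at most $\beta$ belongs to one of them.
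\item $P_\sigma(\beta)$ is closed under restriction to intervals.
\item If $\xi\in F_\sigma(\beta)$ then $P_\sigma(\xi)=\{s\restriction\xi\colon s\in P_\sigma(\beta)\}\subseteq P_\sigma(\beta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $F_\sigma(\beta)$ is closed, it contains the height of every generator of $P_\sigma(\beta)$. There are at most $\theta$ many $\sigma$-small patterns of each height, and (a) follows. For (b), note that a pattern $s$ has support of size at most $\theta$, and so has at most $\theta$ different restrictions $s\restriction\xi$. For (c) and (d), note that $s\mapsto s\restriction\xi$ is a homomorphism which preserves $\sigma$-smallness, and that $E_\sigma(\xi)=E_\sigma(\beta)\cap\xi$ when $\xi\in F_\sigma(\beta)$.
\end{proof}

Fix enumerations $P_\sigma(\xi)=\{p(\sigma,\xi,k)\colon k<\theta\}$. For a stage $\sigma=\mu\cdot\nu+\tau$, let $O_\sigma$ be the discrete space $(\tau+1)\times\theta$. Let $G=\prod_\sigma O_\sigma$ with the product topology, so that a basic open set constrains finitely many coordinates.

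\begin{defn}\label{e}
Let $g\in G$. We define sets $e^g_\beta\subseteq\theta\times\beta$ by recursion on $\beta<\kappa$, using the notation
\[
c^g(\alpha,\beta)=(e^g_\alpha+e^g_\beta)\restriction\min\{\alpha,\beta\}.
\]
Let $e^g_0=\emptyset$ and $e^g_{\beta+1}=e^g_\beta$. Suppose that $\beta$ is a limit, $[\gamma,\delta)$ is a block of $\beta$ with label $\sigma$, and $g(\sigma)=(j,k)$. Let $\xi$ be the element of $F_\sigma(\delta)$ such that $\otp(F_\sigma(\delta)\cap\xi)=j$, or $0$ if there is none. Put
\[
m^g_{\sigma,\delta}=c^g(\xi,\delta)+p(\sigma,\xi,k),
\]
and let $e^g_\beta$ agree with $e^g_\delta+m^g_{\sigma,\delta}$ on $[\gamma,\delta)$.
\end{defn}

Thus $e^g_\delta+m^g_{\sigma,\delta}$ agrees with $e^g_\xi+p(\sigma,\xi,k)$ below $\xi$, and with $e^g_\delta$ from $\xi$ on. By Lemma \ref{F}(d),
\begin{equation}\label{one}
e^g_\eta=e^g_\beta\restriction\eta\qquad\text{for all }\eta\in\Lim(C_\beta).
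\end{equation}
It is essential here that there is just one club at $\eta$. The following lemma is the finiteness statement described in the introduction.

\begin{lem}\label{finite}
Let $\alpha\le\beta<\kappa$.
\begin{enumerate}[(a)]
\item $c^g(\alpha,\beta)$ is a pattern for every $g\in G$.
\item The map $g\mapsto c^g(\alpha,\beta)$ is locally constant on $G$.
\item If $\alpha\in F_\sigma(\beta)$ then $c^g(\alpha,\beta)\in P_\sigma(\alpha)$ for every $g\in G$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $\beta$, and may assume $\alpha<\beta$. If $\beta=\beta'+1$ then $c^g(\alpha,\beta)=c^g(\alpha,\beta')$ and we are done. So let $\beta$ be a limit, and let $\eta$ be the largest element of $\{0\}\cup\Lim(C_\beta)$ with $\eta\le\alpha$. Only finitely many blocks of $\beta$ meet $[\eta,\alpha)$. List them as $[\gamma_r,\delta_r)$ for $r<q$, with labels $\sigma_r$. By \eqref{one},
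\begin{equation}\label{sum}
c^g(\alpha,\beta)=c^g(\eta,\alpha)+\sum_{r<q}\bigl(m^g_{\sigma_r,\delta_r}+c^g(\alpha,\delta_r)\bigr)\restriction\bigl([\gamma_r,\delta_r)\cap\alpha\bigr).
\end{equation}
Here $m^g_{\sigma_r,\delta_r}=c^g(\xi_r,\delta_r)+p(\sigma_r,\xi_r,k_r)$, where $\xi_r\in F_{\sigma_r}(\delta_r)$ and $k_r$ are determined by $g(\sigma_r)$. Every occurrence of $c^g$ on the right has both arguments below $\beta$, so (a) follows. So does (b): first fix the finitely many values $g(\sigma_r)$, and then apply the inductive hypothesis finitely many times.

For (c), suppose $\alpha\in F_\sigma(\beta)$. Then some $\gamma\in C_\beta\setminus\alpha$ has $\ell_\beta(\gamma)\le\sigma$, and $\eta$ and all the $\delta_r$ are at most $\gamma$. Hence $\sigma_r\le\sigma$, and $\eta$, $\delta_r$, $\xi_r$ all belong to $F_\sigma(\beta)$. By the inductive hypothesis and Lemmas \ref{F}(c) and \ref{P}, each term of \eqref{sum} lies in $P_\sigma(\beta)$. The sum has support included in $\alpha$, so it lies in $P_\sigma(\alpha)$.
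\end{proof}

In particular, the support of $m^g_{\sigma,\delta}$ is included in $E_\sigma(\delta)$. We next show that the value of $e^g_\beta$ at $\zeta$ is settled at stage $\rho(\zeta,\beta)$.

\begin{lem}\label{value}
Let $\zeta<\beta<\kappa$ and $\sigma=\rho(\zeta,\beta)$.
\begin{enumerate}[(a)]
\item $e^g_\beta\restriction\{\zeta\}$ depends only on $g\restriction(\sigma+1)$.
\item If $\sigma>0$, there is a $\sigma$-top $\delta\in F_\sigma(\beta)$ with $\zeta<\delta<\beta$ such that:
\begin{itemize}
\item $e^g_\beta$ and $e^g_\delta+m^g_{\sigma,\delta}$ agree at $\zeta$ for all $g\in G$.
\item $\rho(\zeta',\beta)=\sigma$ for all $\zeta'\in E_\sigma(\beta)\cap[\zeta,\delta)$.
\end{itemize}
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $\beta$. If $\beta=\zeta+1$, then $\sigma=0$ and $e^g_\beta\restriction\{\zeta\}=\emptyset$. At other successors both statements are inherited from the predecessor. So let $\beta$ be a limit, and let $\zeta$ lie in its block $[\gamma',\delta')$, with label $\sigma'$. By \eqref{rho} we have $\sigma'\le\sigma$, so $F_\sigma(\delta')$ is an initial segment of $F_\sigma(\beta)$.

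Suppose $\sigma'<\sigma$. Then $\rho(\zeta,\delta')=\sigma$, so $\zeta$ is not in the support of $m^g_{\sigma',\delta'}$. Hence $e^g_\beta$ and $e^g_{\delta'}$ agree at $\zeta$ for all $g$. Both statements now follow from \eqref{rho} and the inductive hypothesis for $\delta'$.

Suppose $\sigma'=\sigma$. Then $\delta=\delta'$ satisfies (b), by Definition \ref{e} and \eqref{rho}. For (a), the value $g(\sigma)$ determines the ordinals $\xi$ and $k$ of Definition \ref{e}. If $\zeta<\xi$, then $\zeta\in E_\sigma(\xi)$ and $e^g_\beta$ agrees at $\zeta$ with $e^g_\xi+p(\sigma,\xi,k)$. Otherwise $e^g_\beta$ agrees at $\zeta$ with $e^g_\delta$, and $\zeta\in E_\sigma(\delta)$. In either case the inductive hypothesis applies.
\end{proof}

We come to the main lemma. If a left and a right object agree on their common part at some stage, then the later values of $g$ can be chosen so that they are never separated.

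\begin{lem}\label{amalgamation}
Let $\sigma_0$ be a stage. For $i\in\{L,R\}$ let $\beta_i<\kappa$ and $s_i\in P_{\sigma_0}(\beta_i)$, and write $y^g_i=e^g_{\beta_i}+s_i$. Suppose that for some $g^*\in G$ the sets $y^{g^*}_L$ and $y^{g^*}_R$ agree on $E_{\sigma_0}(\beta_L)\cap E_{\sigma_0}(\beta_R)$. Then there is $g\in G$ such that $y^g_L$ and $y^g_R$ agree on $\min\{\beta_L,\beta_R\}$.
\end{lem}

\begin{proof}
Let $X_\sigma=E_\sigma(\beta_L)\cap E_\sigma(\beta_R)$. These sets increase with $\sigma$, and their union is $\min\{\beta_L,\beta_R\}$. So it suffices to construct $g$ by recursion in such a way that for every $\sigma\ge\sigma_0$:
\begin{equation}\label{inv}
y^h_L\text{ and }y^h_R\text{ agree on }X_\sigma\text{ for all }h\in G\text{ extending }g\restriction(\sigma+1).
\end{equation}
Put $g\restriction(\sigma_0+1)=g^*\restriction(\sigma_0+1)$. Then \eqref{inv} holds at $\sigma_0$ by Lemma \ref{value}(a).

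Now suppose $\sigma>\sigma_0$ and $g\restriction\sigma$ has been defined. Let
\[
N_i=\{\zeta\in X_\sigma\colon\rho(\zeta,\beta_i)=\sigma\}.
\]
A point of $X_\sigma$ outside $N_L\cup N_R$ lies in $X_{\sigma'}$ for some $\sigma'\in[\sigma_0,\sigma)$, and so has already been handled. If $N_L\cup N_R$ is empty, choose $g(\sigma)$ arbitrarily. Otherwise let
\[
\xi=\sup\{\zeta+1\colon\zeta\in N_L\cup N_R\}.
\]
The sets $F_\sigma(\beta_L)$ and $F_\sigma(\beta_R)$ are closed. So both contain $\xi$, and both have $F_\sigma(\xi)$ as an initial segment.

If $N_i\ne\emptyset$, then by Lemmas \ref{value}(b) and \ref{top} there is a unique $\sigma$-top $\delta_i\in F_\sigma(\beta_i)$, and $N_i\subseteq\delta_i$. We claim that $\xi\le\delta_i$. Suppose for instance that $\delta_L<\xi$. Then there is $\zeta\in N_R$ with $\delta_L\le\zeta<\delta_R$. As $\delta_L\in F_\sigma(\xi)$, the set $F_\sigma(\beta_R)$ contains two $\sigma$-tops, which is impossible.

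By the claim and the last clause of Lemma \ref{value}(b), each $N_i$ is a final segment of $E_\sigma(\xi)$. So one of them includes the other, and by symmetry we may assume that $N_L\subseteq N_R$. Moreover,
\begin{equation}\label{old}
\rho(\zeta,\xi)<\sigma\qquad\text{for all }\zeta\in E_\sigma(\xi).
\end{equation}
Indeed, otherwise Lemma \ref{value}(b) would give a $\sigma$-top in $F_\sigma(\xi)$ below $\xi\le\delta_R$, and $F_\sigma(\beta_R)$ would again contain two $\sigma$-tops.

Fix any $f\in G$ extending $g\restriction\sigma$, and let
\[
p=(y^f_L+e^f_\xi)\restriction\xi=c^f(\xi,\beta_L)+(s_L\restriction\xi).
\]
By Lemmas \ref{finite}(c) and \ref{P}, $p=p(\sigma,\xi,k)$ for some $k<\theta$. Let $j=\otp(F_\sigma(\xi)\cap\xi)$. Since $\xi\in F_\sigma(\delta_R)$, Lemma \ref{top} gives $(j,k)\in O_\sigma$. We set $g(\sigma)=(j,k)$.

To verify \eqref{inv}, let $h$ extend $g\restriction(\sigma+1)$. Suppose $\zeta\in N_i$. Then $\xi$ is the element of $F_\sigma(\delta_i)$ selected by $j$ in Definition \ref{e}. Also $\zeta$ is not in the support of $s_i$, because $\rho(\zeta,\beta_i)>\sigma_0$. So by Lemma \ref{value}(b), $y^h_i$ agrees with $e^h_\xi+p$ at $\zeta$. In particular $y^h_L$ and $y^h_R$ agree on $N_L$.

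Finally let $\zeta\in N_R\setminus N_L$. By \eqref{old} and Lemma \ref{value}(a), $e^h_\xi$ and $e^f_\xi$ agree at $\zeta$. Since $\rho(\zeta,\beta_L)<\sigma$, so do $y^h_L$ and $y^f_L$. Therefore the sets
\[
y^h_R,\qquad e^h_\xi+p,\qquad e^f_\xi+p,\qquad y^f_L,\qquad y^h_L
\]
all agree at $\zeta$, as required.
\end{proof}

\section{Obtaining a Souslin Tree from $\CH+\square_{\omega_1}$}\label{obtaining}

A sequence $\vec a=\langle a_\beta\colon\beta<\kappa\rangle$ with $a_\beta\subseteq\beta$ is \emph{$\chi$-coherent} if $|a_\alpha\sd(a_\beta\cap\alpha)|<\chi$ whenever $\alpha<\beta$. It generates the tree
\[
T_\chi(\vec a)=\{(\beta,b)\colon\beta<\kappa,\ b\subseteq\beta,\ |b\sd a_\beta|<\chi\},
\]
in which $(\alpha,a)\le(\beta,b)$ if and only if $\alpha\le\beta$ and $a=b\cap\alpha$. The levels of this tree have size at most $\mu$. Every node has two immediate successors, and has extensions on all higher levels. So the tree is Souslin as soon as it has no antichain of size $\kappa$. When $\chi=\omega$ the tree is called \emph{uniformly coherent}. When $\chi=\mu$ it is \emph{$\mu$-complete}, meaning that every chain of size less than $\mu$ has an upper bound.

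\begin{theorem}\label{main}
Suppose that $\theta$ is an infinite cardinal, $2^\theta=\theta^+$, and $\square_{\theta^+}$ holds. Then for each infinite cardinal $\chi\le\theta^+$ there is a $\theta^{++}$-Souslin tree of the form $T_\chi(\vec a)$. In particular there is a uniformly coherent $\theta^{++}$-Souslin tree, and there is a $\theta^+$-complete one.
\end{theorem}

We prove this using the objects of the previous two sections. The Hewitt--Marczewski--Pondiczery theorem \cite[2.3.15]{engelking} states that a product of at most $2^\theta$ spaces of density at most $\theta$ has density at most $\theta$. So we may fix a dense subset $\{g_n\colon n<\theta\}$ of $G$. Let
\[
a^n_\beta=(e^{g_n}_\beta)_n.
\]
By Lemma \ref{finite}(a), each sequence $\vec a^{\,n}=\langle a^n_\beta\colon\beta<\kappa\rangle$ is $\chi$-coherent. Let $T^n=T_\chi(\vec a^{\,n})$. A \emph{row} is a sequence $\langle x_n\colon n<\theta\rangle$ of nodes $x_n\in T^n$ which all have the same level.

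\begin{lem}\label{coloring}
The rows can be colored with $\mu$ colors so that whenever $\langle x_n\colon n<\theta\rangle$ and $\langle x'_n\colon n<\theta\rangle$ have the same color, there is $n$ such that $x_n$ and $x'_n$ are comparable in $T^n$.
\end{lem}

\begin{proof}
Fix $g^*\in G$. Given a row on level $\beta$, let $s$ be the pattern such that $x_n=(\beta,a^n_\beta\sd(s)_n)$ for all $n$. Let $\sigma$ be least with $s\in P_\sigma(\beta)$. The color of the row consists of $\sigma$ together with the set
\[
\bigl\{(n,\otp(E_\sigma(\beta)\cap\zeta))\colon(n,\zeta)\in(e^{g^*}_\beta+s)\restriction E_\sigma(\beta)\bigr\}.
\]
This is a subset of $\theta\times\mu$ of size at most $\theta$, so there are at most $\mu$ colors.

Consider two rows of the same color, on levels $\alpha\le\beta$, with patterns $s$ and $t$ and common stage $\sigma$. The set $E_\sigma(\alpha)\cap E_\sigma(\beta)$ is an initial segment of both $E_\sigma(\alpha)$ and $E_\sigma(\beta)$, so $e^{g^*}_\alpha+s$ and $e^{g^*}_\beta+t$ agree on it. Hence the set
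\[
U=\{g\in G\colon c^g(\alpha,\beta)=s+(t\restriction\alpha)\}
\]
is nonempty by Lemma \ref{amalgamation}. It is open by Lemma \ref{finite}(b), so it contains some $g_n$. Taking $n$-th sections gives
\[
a^n_\alpha\sd(s)_n=(a^n_\beta\sd(t)_n)\cap\alpha,
\]
which says that the $n$-th nodes of the two rows are comparable.
\end{proof}

\begin{lem}\label{some}
Some $T^n$ has no antichain of size $\kappa$.
\end{lem}

\begin{proof}
Suppose that for each $n<\theta$ we have an injective enumeration $\langle z^\varepsilon_n\colon\varepsilon<\kappa\rangle$ of an antichain in $T^n$. For each $\varepsilon$, extend the nodes $z^\varepsilon_n$, $n<\theta$, to a common level. This gives a row $\langle x^\varepsilon_n\colon n<\theta\rangle$. There are $\varepsilon\ne\varepsilon'$ whose rows have the same color, so $x^\varepsilon_n$ and $x^{\varepsilon'}_n$ are comparable for some $n$. Then $z^\varepsilon_n$ and $z^{\varepsilon'}_n$ are comparable, a contradiction.
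\end{proof}

Theorem \ref{main} is now proved.

\begin{remark}
The family $\langle T^n\colon n<\theta\rangle$ has the same kind of absoluteness as a super-Souslin tree. An outer model with no new subsets of $\theta$ has no new functions from $\theta$ to $\mu$, and hence no new rows. If $\kappa$ remains a cardinal there, the proof of Lemma \ref{some} shows that one of the trees $T^n$ is Souslin in that model.
\end{remark}

\begin{remark}
Granted the consistency of a weakly compact cardinal, $\square_{\omega_1}$ cannot be replaced by $\square_{\omega_1,2}$ in Theorem \ref{main}. Indeed, apply the main theorem of \cite{susice} with the anticipated iteration taken to be trivial. This gives a model of $\square_{\omega_1,2}$ in which every $\aleph_2$-Aronszajn tree is special, and so is not Souslin. The forcing adds no reals and turns the weakly compact cardinal into $\aleph_2$, so $\CH$ holds there.
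\end{remark}

\begin{cor}
If $\CH$ and $\SH(\aleph_2)$ hold, then $\aleph_2$ is a Mahlo cardinal in $L$.
\end{cor}

\begin{proof}
Otherwise $\square_{\omega_1}$ holds by \cite{jensen}, and Theorem \ref{main} applies with $\theta=\omega$.
\end{proof}

The analogue of the next corollary for uncountable $\theta$ was noted in \cite{sdfa}.

\begin{cor}
If $\CH$ and $\omega_2\rightarrow(\omega_2,\omega_1+2)^2$ hold, then $\aleph_2$ is a Mahlo cardinal in $L$.
\end{cor}

\begin{proof}
Raghavan and Todorcevic \cite{raghavan_todorcevic} proved that a $\lambda^+$-Souslin tree yields $\lambda^+\nrightarrow(\lambda^+,\nu+2)^2$, where $\nu$ is the least cardinal with $\lambda^\nu>\lambda$. Under $\CH$, for $\lambda=\aleph_1$ we have $\nu=\aleph_1$. So the hypotheses imply $\SH(\aleph_2)$.
\end{proof}

\section{The Result for $\square(\omega_2)$}

The cardinal $\mathfrak{b}_{\omega_1}$ is the least size of a family $B$ of functions from $\omega_1$ to $\omega_1$ such that for every $h\colon\omega_1\to\omega_1$, some $f\in B$ satisfies $h(i)\le f(i)$ for unboundedly many $i$. The equality $\mathfrak{b}_{\omega_1}=\aleph_2$ follows from $2^{\aleph_1}=\aleph_2$, but it places no bound on $2^{\aleph_1}$.

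\begin{theorem}\label{second}
Suppose that $\CH$, $\mathfrak{b}_{\omega_1}=\aleph_2$, and $\square(\omega_2)$ hold. Then there is a uniformly coherent $\aleph_2$-Souslin tree.
\end{theorem}

By Theorem \ref{main} we may assume that $\square_{\omega_1}$ fails. This failure is what will let us treat $\aleph_1$ many trees at once. Fix a $\square(\omega_2)$-sequence $\langle C_\beta\colon\beta\in\Lim(\omega_2)\rangle$ with $0\in C_\beta$ for all $\beta$, and define blocks as before.

\begin{lem}\label{stable}
Suppose that $\square_{\omega_1}$ fails. Let $K\subseteq\Lim(\omega_2)$ be club, and write $A_\beta=K\cap\Lim(C_\beta)$. Let $v_\eta\colon\omega_1\to\eta$, for $\eta\in K$, be functions such that $v_\eta\le v_\beta$ pointwise whenever $\beta\in K$ and $\eta\in A_\beta$. Then for stationarily many $\beta\in K$, the set $A_\beta$ is unbounded in $\beta$ and $\langle v_\eta\colon\eta\in A_\beta\rangle$ is eventually constant.
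\end{lem}

\begin{proof}
We assume the conclusion fails and build a $\square_{\omega_1}$-sequence. Note that $A_\beta$ is closed in $\beta$, and that $A_\eta=A_\beta\cap\eta$ for $\eta\in A_\beta$. In particular $\langle v_\eta\colon\eta\in A_\beta\rangle$ is pointwise nondecreasing.

Let $Z$ be the set of $\beta\in K$ such that $A_\beta$ is unbounded in $\beta$ and this sequence is not eventually constant. Thus $Z\subseteq\Lim(K)$. A nondecreasing sequence with a constant cofinal subsequence is eventually constant. So after shrinking $K$ we may assume that $\min K>\omega_1$ and that $Z$ contains every point of $\Lim(K)$ of cofinality $\omega_1$.

For $\beta\in Z$, let $\nu(\beta)$ be the least $\nu\le\omega_1$ such that $\langle v_\eta\restriction\nu\colon\eta\in A_\beta\rangle$ is not eventually constant. Let $u_\beta$ be the union, over $j<\nu(\beta)$, of the eventual values of $v_\eta\restriction j$. Define a function $d_\beta$ on $A_\beta$ as follows:
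\begin{itemize}
\item If $\nu(\beta)=i+1$, let $d_\beta(\eta)=v_\eta(i)$ when $v_\eta\restriction i=u_\beta$, and $d_\beta(\eta)=0$ otherwise.
\item If $\nu(\beta)$ is a limit, let $d_\beta(\eta)$ be the largest $j\le\nu(\beta)$ such that $v_\eta\restriction j=u_\beta\restriction j$.
\end{itemize}
Once $v_\eta\restriction j$ attains its eventual value, it keeps that value. It follows that $d_\beta$ is nondecreasing and has no largest value. In the first case its range is bounded by $v_\beta(i)$, and in the second its range is a cofinal subset of $\nu(\beta)$. So in both cases the range is bounded below $\beta$.

Let $D_\beta$ be the set of $\eta\in\Lim(A_\beta)$ such that $d_\beta\restriction A_\eta$ has no largest value. This set is closed in $\beta$, and it is unbounded if $\cf\beta=\omega_1$. Since $d_\beta$ is strictly increasing on $D_\beta$, we have $\otp D_\beta<\beta$.

Let $\eta\in D_\beta$. We claim that $\eta\in Z$ and $d_\eta=d_\beta\restriction A_\eta$. If $\nu(\beta)=i+1$, then as $\eta'$ runs through $A_\eta$, the function $v_{\eta'}\restriction i$ is eventually $u_\beta$ while $v_{\eta'}(i)$ is not eventually constant. So $\nu(\eta)=i+1$ and $u_\eta=u_\beta$. If $\nu(\beta)$ is a limit, let $\nu'$ be the limit ordinal $\sup d_\beta[A_\eta]$. For each $j<\nu'$ the function $v_{\eta'}\restriction j$ is eventually $u_\beta\restriction j$, but no $\eta'\in A_\eta$ has $v_{\eta'}\restriction\nu'=u_\beta\restriction\nu'$. So $\nu(\eta)=\nu'$ and $u_\eta=u_\beta\restriction\nu'$. The claim follows in both cases, and therefore
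\begin{equation}\label{D}
D_\eta=D_\beta\cap\eta\qquad\text{for all }\eta\in D_\beta.
\end{equation}

It remains to reduce the order types, which we do by a standard argument. First, for each $\delta<\omega_2$ there is a sequence indexed by the limit ordinals up to and including $\delta$ which satisfies clauses (1)--(3) in the definition of $\square_{\omega_1}$. This is seen by induction. For limit $\delta$, take a club in $\delta$ of order type $\cf\delta$ which contains $0$, and use its initial segments at its limit points and at $\delta$. On each interval $(\gamma,\gamma']$ between consecutive points of the club, use the sequence for $\gamma'$ with all ordinals up to $\gamma$ removed.

Now define $C^*_\beta$ by recursion on $\beta\in\Lim(\omega_2)$:
\begin{itemize}
\item On each interval $(\gamma,\gamma')$ between consecutive points of $\{0\}\cup\Lim(K)$, use a sequence for $\gamma'$ as above, with all ordinals up to $\gamma$ removed.
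\item If $\beta\in Z$ and $D_\beta$ is unbounded in $\beta$, let $C^*_\beta$ be the image of $C^*_{\otp D_\beta}$ under the increasing enumeration of $D_\beta$.
\item Every remaining $\beta$ has cofinality $\omega$. Let $C^*_\beta$ be cofinal in $\beta$ of order type $\omega$.
\end{itemize}
Each $C^*_\beta$ is club in $\beta$ and has order type at most $\omega_1$. Coherence needs checking only in the second case. There any $\eta\in\Lim(C^*_\beta)$ is a limit point of $D_\beta$, and $\otp(D_\beta\cap\eta)\in\Lim(C^*_{\otp D_\beta})$. By \eqref{D}, $\eta$ also falls under the second case, and $C^*_\eta=C^*_\beta\cap\eta$ by induction. So $\square_{\omega_1}$ holds, a contradiction.
\end{proof}

\begin{lem}\label{guess}
Assume $\CH$ and $\mathfrak{b}_{\omega_1}=\aleph_2$, and let $Q$ be a set of size $\aleph_2$. There are functions $w_\delta\colon\omega_1\to Q$, for $\delta<\omega_2$, such that for every $w\colon\omega_1\to Q$ and all sufficiently large $\delta<\omega_2$, there is $i$ with $w(i)=w_\delta(i)$.
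\end{lem}

\begin{proof}
We may take $Q=\omega_2$ and replace the domain $\omega_1$ by $\omega_1\times\omega$. For $0<\beta<\omega_2$, use $\CH$ to list the functions from $\omega$ to $\beta$ as $\langle x_{\beta,j}\colon j<\omega_1\rangle$. Let $B$ witness $\mathfrak{b}_{\omega_1}=\aleph_2$, and list $(\omega_2\setminus\{0\})\times B$ as $\langle(\beta_\eta,f_\eta)\colon\eta<\omega_2\rangle$. Write each $\delta<\omega_2$ as an increasing union of countable sets $I_{\delta,i}$, $i<\omega_1$. By diagonalization, choose $w_\delta(i,\cdot)$ to agree somewhere with each member of the countable set
\[
\{x_{\beta_\eta,j}\colon\eta\in I_{\delta,i},\ j\le f_\eta(i)\}.
\]

Given $w$, find $\beta$ and $h\colon\omega_1\to\omega_1$ such that $w(i,\cdot)=x_{\beta,h(i)}$ for all $i$. Choose $\eta$ such that $\beta_\eta=\beta$ and $h(i)\le f_\eta(i)$ for unboundedly many $i$. If $\delta>\eta$, then $\eta\in I_{\delta,i}$ for one of these $i$, and so $w_\delta(i,\cdot)$ agrees somewhere with $w(i,\cdot)$.
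\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Apply Lemma \ref{guess} to the set $Q$ of pairs $(\xi,t)$ such that $\xi<\omega_2$ and $t\subseteq\xi$ is finite. For each $i<\omega_1$ we define sets $a^i_\beta\subseteq\beta$ by recursion. Let $a^i_0=\emptyset$ and $a^i_{\beta+1}=a^i_\beta$. Suppose that $[\gamma,\delta)$ is a block of a limit ordinal $\beta$, and $w_\delta(i)=(\xi,t)$. On this block, let $a^i_\beta$ agree with $(a^i_\xi\sd t)\cup(a^i_\delta\setminus\xi)$ if $\xi\le\delta$, and with $a^i_\delta$ otherwise.

For $\gamma\in C_\beta$ the set $a^i_\beta\cap\gamma$ depends only on $i$ and $C_\beta\cap(\gamma+1)$, and $a^i_\beta\cap\eta=a^i_\eta$ for $\eta\in\Lim(C_\beta)$. Inductively, the set used on a block $[\gamma,\delta)$ differs finitely from $a^i_\delta$. The decomposition used in \eqref{sum} then shows that $\vec a^{\,i}=\langle a^i_\beta\colon\beta<\omega_2\rangle$ is $\omega$-coherent.

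Suppose towards a contradiction that each tree $T_\omega(\vec a^{\,i})$ has an antichain of size $\aleph_2$. Let $W_i$ be the set of nodes which lie below $\aleph_2$ many members of this antichain. Then $W_i$ is closed downwards, and it meets every level because levels have size at most $\aleph_1$. No member of the antichain is in $W_i$, so every node has an extension outside $W_i$.

Fix a bijection $\pi\colon\omega_2\to[\omega_2]^{<\omega}$, and let $K$ be the club of limit ordinals $\eta$ with $\pi[\eta]=[\eta]^{<\omega}$. For $\eta\in K$ and $i<\omega_1$, let $v_\eta(i)$ be the least $\varepsilon$ such that
\[
\bigl(\eta,(a^i_\eta\sd\pi(\varepsilon))\cap\eta\bigr)\in W_i.
\]
Then $v_\eta(i)<\eta$. Since $W_i$ is closed downwards, $v_\eta\le v_\beta$ whenever $\eta,\beta\in K$ and $\eta\in\Lim(C_\beta)$. By Lemma \ref{stable} and Fodor's lemma, there are a stationary set $S$ and $\eta_0\in K$ such that for each $\beta\in S$ we have $\eta_0\in A_\beta$, and $v_\eta=v_{\eta_0}$ for a set of $\eta\in A_\beta$ which is unbounded in $\beta$. Let $x_i=\pi(v_{\eta_0}(i))$, a finite subset of $\eta_0$. Then
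\begin{equation}\label{inside}
\bigl(\xi,(a^i_\beta\sd x_i)\cap\xi\bigr)\in W_i\qquad\text{for all }\beta\in S,\ \xi<\beta,\ i<\omega_1.
\end{equation}

Call $c$ a \emph{stem} if $c=C_\beta\cap(\gamma+1)$ for some $\beta\in S$ and $\gamma\in C_\beta\setminus\eta_0$. For each $i$, such a stem determines the node $(\gamma,(a^i_\beta\cap\gamma)\sd x_i)$. Choose an extension $(\xi_i,a^i_{\xi_i}\sd t_i)$ of this node outside $W_i$. Then choose $b(c)<\omega_2$ above all the $\xi_i$, and so large that for every $\delta\ge b(c)$ there is $i$ with $w_\delta(i)=(\xi_i,t_i)$.

We claim that if $\beta\in S$ and the stem $c$ is an initial segment of $C_\beta$, then $\delta=\min(C_\beta\setminus c)$ is less than $b(c)$. Otherwise pick $i$ with $w_\delta(i)=(\xi_i,t_i)$, and let $\gamma=\max c$. By construction $a^i_\beta$ agrees with $a^i_{\xi_i}\sd t_i$ on $[\gamma,\xi_i)$. Since $x_i\subseteq\gamma$, we get $(a^i_\beta\sd x_i)\cap\xi_i=a^i_{\xi_i}\sd t_i$, contrary to \eqref{inside}.

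Every stem is either finite or the union of some $C_\eta$ with a finite set. So at most $\aleph_1$ stems have any given maximum. Hence there is a club $D$ of limit ordinals $\alpha>\eta_0$ such that $b(c)<\alpha$ for all stems $c$ with $\max c<\alpha$. Let $\alpha\in D$, and let $\beta\in S$ be above $\alpha$. If $C_\beta\cap\alpha$ had a largest element, it would be a stem violating the claim. So $\alpha\in\Lim(C_\beta)$ and $C_\alpha=C_\beta\cap\alpha$. As $S$ is unbounded, the clubs $C_\alpha$ for $\alpha\in D$ end-extend one another. Their union is a thread, which is a contradiction.
\end{proof}

By results of Jensen and Todorcevic \cite[(1.10)]{partitioning}, $\square(\omega_2)$ holds unless $\aleph_2$ is weakly compact in $L$. Theorem \ref{second} therefore gives:

\begin{cor}
If $\CH$, $\mathfrak{b}_{\omega_1}=\aleph_2$, and $\SH(\aleph_2)$ hold, then $\aleph_2$ is weakly compact in $L$.
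\end{cor}

\end{document}
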